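\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Prob}{Problem}
\newtheorem{Subprob}{Subproblem}[Prob]
\theoremstyle{remark}
\newtheorem{Ex}{Example}
\newtheorem{Rem}{Remark}
\newcommand{\const}{\mathrm{const}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}

\title{One telescope determines the metric of a space-time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An observer records how freely falling bodies move on the celestial sphere, and has no access to distances, redshifts or proper times. We prove that this record determines the metric of any smooth globally hyperbolic 4-dimensional space-time, up to a constant factor, on the whole region seen during the observation. No field equation, symmetry, analyticity or genericity is assumed, and gravitational lensing is allowed. We also show that a generic metric is determined locally by an arbitrarily small open family of bodies watched for an arbitrarily short time, and that genericity cannot be dropped in this second statement.
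\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth globally hyperbolic space-time of dimension $4$ and signature $(-,+,+,+)$. An \emph{observer} is a smooth future-directed timelike curve $\mu:[s_-,s_+]\to M$. It need not be a geodesic, and $s$ need not be its proper time. A \emph{body} is an unparameterized timelike geodesic. A \emph{homothety} is a diffeomorphism $\varphi$ with $\varphi^*\bar g=\const\cdot g$.

The idea of reading the metric off free fall goes back to Weyl \cite{Weyl}, who showed that the light cones and the unparameterized geodesics together fix it up to a constant factor. Ehlers, Pirani and Schild \cite{EPS} built an axiomatics of general relativity on this idea. What the geodesics alone determine was studied, among others, by Hall and Lonie \cite{HL}, by Kiosak and Matveev \cite{KM}, and by Matveev \cite{Matveev}, who proved that they determine a generic metric and explained how to compute it.

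All these results start from the geodesics as curves in $M$, and an astronomer is not given such curves. In \cite{Matveev} they are obtained from two telescopes, each supplying two angles. This presupposes that one knows which readings of the two telescopes refer to the same event. A single telescope gives only a curve on the sky. Two bodies seen in the same direction at the same moment may be colliding, or may be light years apart, so even the set of events is unknown. One might expect the loss to be final. In Newtonian kinematics the motions $x(t)$ and $\const\cdot x(t)$ look alike from the origin, which is the classical unobservability of range in bearings-only tracking \cite{NA}.

\begin{Prob}\label{P1}
Is the metric determined by what one telescope sees?
\end{Prob}

Let us make the question precise. The events whose light first reaches the observer during the observation form the open set
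$$W=I^-(\mu(s_+))\setminus J^-(\mu(s_-)).$$
For $x\in W$ let $s(x)$ be the least $s$ with $x\in J^-(\mu(s))$. If $x$ is not on $\mu$, it is joined to $\mu(s(x))$ by one or several null geodesics, which we call the \emph{direct rays} of $x$. The \emph{sky} at time $s$ is the round sphere of past null directions at $\mu(s)$, and $\mathcal S$ is the union of the skies for $s_-<s<s_+$. From now on bodies are inextendible geodesics of $W$. They form a 6-dimensional manifold $G$. The \emph{track} of a body is the subset of $\mathcal S$ formed by the direct rays of its points, together with the set of times at which the body meets $\mu$.

As in \cite{Matveev}, the bodies come in a 6-parameter family, by which we mean an open set $\cA\subseteq G$. Two observers $\mu,\bar\mu$ in space-times $(M,g),(\bar M,\bar g)$, watching families $\cA,\bar\cA$, \emph{see the same picture} if there exist
\begin{itemize}
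\item a diffeomorphism $\psi:\mathcal S\to\bar{\mathcal S}$ that maps skies isometrically onto skies and preserves their order in time, and
\item a homeomorphism $\Phi:\cA\to\bar\cA$ such that $\psi$ takes the track of every $\gamma\in\cA$ to the track of $\Phi(\gamma)$.
\end{itemize}
Thus the observers measure angles, but have neither a clock nor a gyroscope. The bodies are labelled continuously, but otherwise arbitrarily. Our main result answers Problem \ref{P1}.

\begin{Th}\label{main}
Suppose that each of the families $\cA,\bar\cA$ contains all bodies passing through some neighborhood of the corresponding observer (for example, $\cA=G$ and $\bar\cA=\bar G$). If the observers see the same picture, then there is a homothety $\varphi:W\to\bar W$ that takes $\mu$ to $\bar\mu$ and induces $\psi$.
\end{Th}

The conclusion cannot be improved, since the tracks depend only on $W$ and do not change when $g$ is multiplied by a constant. If the observer has a clock, the constant is determined too. In any case the Einstein tensor is determined on $W$. In particular, one telescope tells apart the non-homothetic cosmological metrics with common geodesics discussed in \cite{Matveev,Nurowski}.

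The closest earlier result known to us is due to Kurylev, Lassas and Uhlmann \cite{KLU}. They recover the conformal class on relatively compact parts of the same set $W$. In their data every event is an individual flash, observed on an \emph{open set} of space-time whose conformal structure is known. Our data are different, so neither theorem contains the other: we observe from one curve, are not given the events, and recover the conformal factor as well. Measurements at a single point have been combined with active sources in \cite{NOT}. Observational cosmology \cite{Ellis,Stebbins} works with one observer, but relies on redshifts and distance indicators. We do not know of an earlier uniqueness theorem that uses apparent positions only.

The proof divides Problem \ref{P1} into three parts.

\begin{Subprob}\label{S1} Find the metric near the observer.\end{Subprob}
\begin{Subprob}\label{S2} Continue it along the light rays up to their cut points.\end{Subprob}
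\begin{Subprob}\label{S3} Continue it across the cut locus.\end{Subprob}

The first part is the hardest. Because light has finite speed, the track of a passing body is asymmetric in time. This effect is known in astrometry \cite{BL}, and near the observer it gives the distance approximately. To remove the error we use that the geodesic equation is polynomial in the velocity. The error then reduces to one function, which would have to grow like $r^{-2}$ as the distance $r$ tends to zero, and therefore vanishes. In the second part we show that the Poisson brackets of the observed angles carry the distance along the rays. The idea of comparing the symplectic forms of two systems with the same trajectories comes from \cite{MT}.

Theorem \ref{main} uses bodies that pass close to the observer with speed close to that of light. Real bodies are mostly distant and slow, which leads to the second question.

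\begin{Prob}\label{P2}
What is determined by a small family of bodies?
\end{Prob}

In Section \ref{small} we prove that

\smallskip\noindent
{\it for a generic metric, an arbitrarily small neighborhood of a generic body, watched for an arbitrarily short time, determines the metric near this body up to a constant factor.}
\smallskip

\noindent The competing metric is arbitrary, and the nondegeneracy condition is explicit. Example \ref{ex} shows that some such condition is necessary. Both of our theorems concern exact data; we do not discuss stability.

\section{Problem \ref{P1}: the tracks determine the metric.}

\subsection{Optical coordinates and the equations of motion.}

Choose an orthonormal frame $e_0,\dots,e_3$ along $\mu$ with $\dot\mu=N(s)e_0$. Identify each sky with the unit sphere $S^2$ in the span of $e_1,e_2,e_3$, and put
$$X(s,\theta,r)=\exp_{\mu(s)}\bigl(rN(s)(\theta-e_0)\bigr),\qquad s_-<s<s_+ .$$
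Let $\cD$ be the set of $(s,\theta,r)$ with $r\ge0$ for which $X$ is defined and does not lie in $I^-(\mu(s))$. Let $\cD^\circ$ consist of those $(s,\theta,r)$ with $r>0$ for which $(s,\theta,r_1)\in\cD$ for some $r_1>r$. We use the following standard consequences of global hyperbolicity, see \cite[Chapter 9]{BEE} and \cite[\S2]{KLU}.
\begin{itemize}
\item $W$ is globally hyperbolic. The function $s$ is continuous on $W$ and strictly increases along bodies. The map $X:\cD\to W$ is proper and onto.
\item $\cD^\circ$ is open, and $X$ maps it diffeomorphically onto an open set $U$. Every point of $U$ has exactly one direct ray, and $U\cup\mu$ is open.
\item Every point of the \emph{cut locus} $W\setminus(U\cup\mu)$ either has two direct rays or is conjugate to the observer along a direct ray.
\end{itemize}
We use $(s,\theta,r)$ as coordinates on $U$. By the Gauss lemma,
\begin{equation}\label{metric}
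g=N(s)^2\bigl(-V\,ds^2+2\,ds\,dr+h(d\theta-\beta\,ds,\ d\theta-\beta\,ds)\bigr).
\end{equation}
Here $V$ is a function, $\beta$ a vector and $h$ a positive definite form on the sphere, all depending on $x=(s,\theta,r)$. Note that $\operatorname{grad}s=N^{-2}\partial_r$.

A \emph{state} is a point of $W$ together with a future timelike direction. Over $U$ we parameterize bodies by $s$, denote $d/ds$ by a prime, and put
$$u=\theta',\quad w=r',\quad n=\tfrac12\bigl(V-h(u-\beta,u-\beta)\bigr),\quad m=2(n-w)=-N^{-2}g(x',x').$$
The states over $U$ are the triples $(x,u,m)$ with $m>0$, and $m=0$ gives null directions. Let $p$ and $E>0$ be the $\theta$- and $r$-components of the momentum of a body of unit mass. For each $s$, the functions $(\theta,r,p,E)$ are Darboux coordinates for the natural symplectic form $\omega$ on the set of bodies that are in $U$ at time $s$. The motion has the Hamiltonian
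$$H=\beta\cdot p+\tfrac12VE+\frac{h^{-1}(p,p)+N^2}{2E},$$
so that
\begin{equation}\label{um}
u=\beta+h^{-1}p/E,\qquad m=N^2/E^2 .
\end{equation}
Since $p=-En_u$, $p'=-En_\theta$ and $E'=-En_r$, where subscripts are partial derivatives of $n(x,u)$, the equations of motion are $\theta'=u$ and
\begin{equation}\label{motion}
r'=w=n-\tfrac m2,\qquad m'=2\Bigl(n_r+\tfrac{N'}N\Bigr)m,\qquad hu'=n_{us}+n_{u\theta}u+wn_{ur}-n_rn_u-n_\theta .
\end{equation}
They make sense for all real $m$. We denote the derivative along this system by $D$.

Give the two components of $u$ weight $1$ and give $m$ weight $2$. Let $\cP_k$ be the space of polynomials in $(u,m)$ of weight at most $k$. By \eqref{motion}, $D$ raises the weight by at most $2$. Let $u_k$ be the $k$-th covariant derivative of $u$ along the track with respect to the round metric. Then at every point $x$, for every metric,
\begin{equation}\label{poly}
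f(x;u,m):=(u_1,u_2,u_3)\ \in\ \cP:=(\cP_3)^2\oplus(\cP_5)^2\oplus(\cP_7)^2 .
\end{equation}

For the rest of this section we are in the situation of Theorem \ref{main}. We choose the parameter and the frame of $\bar\mu$ so that $\psi(s,\theta)=(s,\theta)$, and we mark the objects of the second space-time by a bar. Multiplying $\bar g$ by a constant does not change $\bar X$.

\begin{Lem}\label{states}
The rule $\hat\Phi(\gamma,s)=(\Phi(\gamma),s)$ defines a homeomorphism between the sets of states of the bodies of $\cA$ and of $\bar\cA$. It preserves the set of direct rays, and takes states over $\mu$, over $U$ and over the cut locus to states of the same kind. Over $U$ it has the form
$$(s,\theta,r,u,m)\mapsto(s,\theta,\bar r,u,\bar m),\qquad\text{and}\qquad f(s,\theta,r;u,m)=\bar f(s,\theta,\bar r;u,\bar m).$$
\end{Lem}

\begin{proof}
Sending a state to its body and its time is a continuous injection into $G\times\mathbb R$, hence an open embedding. The track of $\gamma$ determines the range of $s$ on $\gamma$, the times when $\gamma$ meets $\mu$, and the direct rays at all other times. So $\hat\Phi$ is a homeomorphism preserving these data.

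A point outside $\mu$ lies in $U$ if and only if all points near it have exactly one direct ray. Indeed, in that case the inverse of $X|_\cD$ is continuous near the point, by properness. By invariance of domain its image is open in the space of all $(s,\theta,r)$, and so lies in $\cD^\circ$. Thus $\hat\Phi$ preserves the property of lying over $U$. The last formula holds because $\gamma$ and $\Phi(\gamma)$ have the same curve $\theta(s)$.
\end{proof}

The task is to show that $\bar r$ does not depend on the velocity. We will then apply the following version of Weyl's argument.

\begin{Lem}\label{weyl}
Suppose that on an open set of states $\bar r$ and $\bar m/m$ are smooth functions of $x$ alone. Then $\varphi(x)=(s,\theta,\bar r(x))$ is locally a homothety.
\end{Lem}

\begin{proof}
The map $\varphi$ takes the bodies in question to their partners. So $(\varphi^*\bar g)(x',x')=-\bar N^2\bar m=e^{2\kappa(x)}g(x',x')$ for an open set of directions $x'$, whence $\varphi^*\bar g=e^{2\kappa}g$. These bodies are geodesics of both $g$ and $e^{2\kappa}g$. Therefore $2d\kappa(x')x'-g(x',x')\operatorname{grad}\kappa$ is parallel to $x'$ for an open set of timelike $x'$, and $d\kappa=0$.
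\end{proof}

\subsection{Subproblem \ref{S1}: the metric near the observer.}

\subsubsection{The flat model and approximate distances.}

For an inertial observer in Minkowski space, $N=V=1$, $\beta=0$, and $h$ is $r^2$ times the round metric. With $|\cdot|$ the round norm, put
$$a=|u|^2,\qquad y=\frac{m-1}r,\qquad b=ra .$$
Equations \eqref{motion} give $u_1=yu$ and
\begin{equation}\label{flat}
\begin{gathered}
w=-\tfrac r2(y+b),\qquad Dm=-2bm,\qquad Da=2ya,\\
Dy=\tfrac12y^2-2a-\tfrac32yb,\qquad Db=\tfrac32yb-\tfrac12b^2 .
\end{gathered}
\end{equation}
Hence $u_k=P_ku$, where $P_1=y$ and $P_{k+1}=DP_k+yP_k$, that is,
\begin{equation}\label{Pk}
P_2=\tfrac32y^2-2a-\tfrac32yb,\qquad P_3=3y^3-12ya-9y^2b+3yb^2+3ab .
\end{equation}
We write $f^0$ for the map \eqref{poly} of this model. If $u\ne0$ and $y\neq0$, the track determines the state:
\begin{equation}\label{range}
y=\frac{\langle u_1,u\rangle}a,\qquad r=\frac{3y^2-4a-2\langle u_2,u\rangle/a}{3ya},\qquad m=1+ry .
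\end{equation}
We will use the compact set of velocities
$$\Omega=\{(\xi,m):\ \tfrac12\le|\xi|\le2,\ \ 0\le m\le\tfrac12\},\qquad \xi=ru,$$
on which \eqref{range} applies.

Now let $g$ and $\mu$ be arbitrary. By \emph{rescaling} we mean the substitution of $(s_0+\varepsilon s,\varepsilon r)$ for $(s,r)$, together with division of the metric by $\varepsilon^2N(s_0)^2$. It does not change $\theta$, $\xi$ and $m$. As $\varepsilon\to0$, the rescaled metric converges to the flat model, and so do \eqref{motion} and \eqref{poly}. The convergence is in $C^\infty$ on compact subsets of $\{r>0\}$, and is locally uniform in $s_0$. This is immediate in rescaled normal coordinates centered at $\mu(s_0)$.

Near $\mu$, the function $Nr$ is the spatial distance from $\mu$ up to terms of second order. This has two consequences.
\begin{itemize}
\item[(A)] The quantity $r|u|$ stays bounded on states converging to a state over $\mu$.
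\item[(B)] Let bodies $\gamma_j$ that miss $\mu$ converge to a causal geodesic crossing $\mu$ with relative speed $v\in(0,1]$. On a fixed short arc around the crossing, $r$ attains its minimum on $\gamma_j$. These states of \emph{closest approach} converge to the crossing. Since $w=0$ at them, $r|u|\to v$ and $m\to1-v^2$.
\end{itemize}

\begin{Lem}\label{approx}
Fix $[s_1,s_2]\subset(s_-,s_+)$ and put $B_\delta=\{s_1\le s\le s_2,\ 0<r<\delta,\ (\xi,m)\in\Omega\}$. For small $\delta$, the map $\hat\Phi$ extends smoothly to $B_\delta$, and $\bar m=0$ wherever $m=0$. After rescaling, $\hat\Phi$ converges to the identity in $C^\infty$ as $\varepsilon\to0$, uniformly in $s_0$.
\end{Lem}

\begin{proof}
First consider a sequence of timelike states in $B_\delta$ with $r\to0$ and with $\bar r/r$ bounded away from $0$ and $\infty$. We claim that
\begin{equation}\label{star}
\bar r/r\to1,\qquad \bar m-m\to0 .
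\end{equation}
Rescale with $\varepsilon=r$. The vector $u_1$ is bounded. As a function of $\bar m$ it is affine, with bounded constant term and with slope close to $u/\bar r$. So $\bar m$ is bounded. Any limit gives two states of the flat model with the same $u,u_1,u_2$, and these coincide by \eqref{range}. This proves \eqref{star}.

Next we exhibit one such sequence. Let $s_1<s_0<s_2$. Choose a state $z_0$ over $\mu(s_0)$ with relative speed in $(\frac34,1)$ such that $\hat\Phi(z_0)$ is not tangent to $\bar\mu$. This is possible since $\hat\Phi$ is injective. Approximate its body by bodies $\gamma_j$ that miss $\mu$. Let $z_j$ be the closest approach of $\gamma_j$. Let $z_j^*$ be the state of $\gamma_j$ for which $\hat\Phi(z_j^*)$ is the closest approach of $\Phi(\gamma_j)$, both minima being taken over the same short time interval. By (B), $z_j\in B_\delta$ for large $j$. Both sequences tend to $z_0$, and $\hat\Phi$ preserves $u$. So (A) and (B) give $\bar r(z_j)\le Cr(z_j)$ and $r(z_j^*)\le C\bar r(z_j^*)$. By minimality,
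$$r(z_j)\le r(z_j^*)\le C\bar r(z_j^*)\le C\bar r(z_j)\le C^2r(z_j),$$
as required.

By \eqref{star}, for small $\delta$ the continuous function $\bar r/r$ omits the values $\frac12$ and $2$ on the timelike part of $B_\delta$. This part is connected, and $\bar r/r\to1$ along $z_j$. Hence $\frac12<\bar r/r<2$ on it, and \eqref{star} holds uniformly.

Let $\Xi$ be the map that keeps $s,\theta,u$ and replaces $r,m$ by the values which \eqref{range} assigns to the true $u,u_1,u_2$. Define $\bar\Xi$ in the same way. After rescaling, both maps converge to the identity in $C^\infty$ in a neighborhood of the velocities in $\Omega$. Since $\bar\Xi\circ\hat\Phi=\Xi$, we get $\hat\Phi=\bar\Xi^{-1}\circ\Xi$. This gives the extension and the convergence.

Finally, $\bar m\ge0$ at a null state by continuity. If $\bar m>0$ there, the continuity of $\hat\Phi^{-1}$ at the image would make this null state timelike.
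\end{proof}

\subsubsection{The linearized problem.}

Choose a local unit vector field $e$ on $S^2$. Let $\nu_0=(e,0)$ and $\nu_1=(e,\frac12)$, two points of $\Omega$. In the next lemma the point $x$ is fixed, and $\partial_r$, $\partial_m$ are taken at fixed $u$.

\begin{Lem}\label{linear}
Functions $\rho,\eta$ on $\Omega$ satisfy $\rho\,\partial_rf^0+\eta\,\partial_mf^0\in\cP$ and
\begin{equation}\label{side}
\eta|_{m=0}=0,\qquad\rho(\nu_0)=0,\qquad\eta(\nu_1)=0
\end{equation}
if and only if $(\rho,\eta)=\alpha\cdot(\rho_0,\eta_0)$, where $\alpha=\rho(\nu_1)/r$ and
$$\rho_0=\frac{2m}{ra},\qquad\eta_0=y\rho_0+m .$$
\end{Lem}

\begin{proof}
Denote $\rho\,\partial_r+\eta\,\partial_m$ by a dot. Then $\dot a=0$, $\dot y=(\eta-y\rho)/r$ and $\dot b=a\rho$. The two components of $u$ are coprime polynomials, so the first condition says that $\dot P_k\in\cP_{2k}$ for $k=1,2,3$. For $k=1$ this gives $\dot y\in\cP_2$. By \eqref{Pk},
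$$\dot P_2=(3y-\tfrac32b)\,\dot y-\tfrac32y\,\dot b,\qquad \dot P_3=\frac{\partial P_3}{\partial y}\,\dot y+(6yb-9y^2+3a)\,\dot b .$$
The first formula gives $y\dot b\in\cP_4$. The second then shows that $a\dot b$ is a polynomial. Since $y$ and $a$ are coprime, $\dot b\in\cP_2$.

On $m=0$ we have $\eta=0$ and $y=-1/r$, so $\rho=r^2\dot y$ is a polynomial in $u$ there. Since $a\rho=\dot b$ has degree at most $2$, this polynomial is constant, and it vanishes because $\rho(\nu_0)=0$. Thus $\dot b$ and $\dot y$ are elements of $\cP_2$ vanishing on $m=0$, that is, multiples of $m$. The condition $\eta(\nu_1)=0$ now gives the stated form. Conversely, for $(\rho_0,\eta_0)$ we have $\dot y=m/r$ and $\dot b=2m/r$, and all conditions hold.
\end{proof}

\subsubsection{Exact distances.}

\begin{Prop}\label{near}
After multiplying $\bar g$ by a constant, there is a neighborhood $T$ of $\mu$ in $W$ with the following properties. On $T\setminus\mu$ the metrics $g$ and $\bar g$ coincide in the coordinates $(s,\theta,r)$, and $\hat\Phi$ fixes all states over $T\setminus\mu$ with $(\xi,m)\in\Omega$.
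\end{Prop}

\begin{proof}
Let $(s,\theta)$ vary in a small compact neighborhood of a given point of $\mathcal S$, and let $r$ be small. Put
$$\bar r_0(x)=\bar r(x,\nu_0),\quad k(x)=2\bar m(x,\nu_1),\quad\rho=\bar r-\bar r_0,\quad\eta=\bar m-km,\quad\alpha(x)=\rho(x,\nu_1)/r .$$
By Lemma \ref{approx}, the conditions \eqref{side} hold at every $x$, and $\alpha\to0$ as $r\to0$. The function $\alpha$ is not changed by rescaling. We will show that it vanishes for small $r$.

Take any sequence of points with $r\to0$ and convergent $(s,\theta)$. Rescale at each of them with $\varepsilon=r$, and work in a fixed small neighborhood of the limit point, which has $r=1$. The index $\varepsilon$ refers to this sequence.

\emph{Step 1: $\rho$ and $\eta$ are multiples of $\alpha$.} Consider
$$F(x;u,m)=f(x;u,m)-\bar f(s,\theta,\bar r_0(x);u,k(x)m).$$
For every $x$ it belongs to $\cP$, by \eqref{poly} applied to both metrics. By Lemma \ref{states}, on $\Omega$ it equals
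$$\bar f(s,\theta,\bar r_0+\rho;u,km+\eta)-\bar f(s,\theta,\bar r_0;u,km)=\rho A_\varepsilon+\eta B_\varepsilon,$$
where $A_\varepsilon$ and $B_\varepsilon$ are the averages of $\partial_{\bar r}\bar f$ and $\partial_{\bar m}\bar f$ over the segment joining the two arguments. By Lemma \ref{approx}, $A_\varepsilon\to\partial_rf^0$ and $B_\varepsilon\to\partial_mf^0$ in $C^\infty$. The two limit vectors are independent at each point of $\Omega$, by \eqref{range}. So the $6\times2$ matrix $(A_\varepsilon,B_\varepsilon)$ has a left inverse $\Lambda_\varepsilon$ that converges in $C^\infty$, and $(\rho,\eta)=\Lambda_\varepsilon F$.

Regard the identity $(A_\varepsilon,B_\varepsilon)\Lambda_\varepsilon F=F$ at all points of $\Omega$, together with \eqref{side}, as a system of linear equations for an element $F$ of the finite-dimensional space $\cP$. Regard $\alpha$ as one more linear form on $\cP$. The coefficients depend smoothly on $x$ and converge in $C^\infty$. By Lemma \ref{linear}, the limit system has a one-dimensional space of solutions, on which $\alpha$ is not zero. Select $\dim\cP-1$ of the equations that are independent at the limit point. Together with $\alpha$ they form a basis of $\cP^*$ for all nearby $x$ and all small $\varepsilon$. Cramer's rule gives
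\begin{equation}\label{factor}
(\rho,\eta)=\alpha(x)\cdot(\rho_\varepsilon,\eta_\varepsilon),\qquad(\rho_\varepsilon,\eta_\varepsilon)\to(\rho_0,\eta_0)\ \text{ in }C^\infty .
\end{equation}

\emph{Step 2: a differential equation for $\alpha$.} Since $\hat\Phi$ takes bodies to bodies and preserves $s$, we have $D\bar r=\bar n(s,\theta,\bar r,u)-\bar m/2$. Write
$$\bar n(s,\theta,\bar r,u)=\bar n(s,\theta,\bar r_0,u)+C_\varepsilon\rho .$$
Here $C_\varepsilon$ converges to the flat value $n_r=-b$. At each $x$, the functions $D\bar r_0$, $\bar n(s,\theta,\bar r_0,u)$ and $km$ belong to $\cP_2$. Hence $D\rho-C_\varepsilon\rho+\eta/2\in\cP_2$. By \eqref{factor},
\begin{equation}\label{key}
\rho_\varepsilon\,(\alpha_s+u\cdot\alpha_\theta+w\,\alpha_r)+\alpha\,(D\rho_\varepsilon-C_\varepsilon\rho_\varepsilon+\tfrac12\eta_\varepsilon)\equiv0\pmod{\cP_2}.
\end{equation}
This is a linear relation for the numbers $\alpha_s,\alpha_\theta,\alpha_r,\alpha$, with coefficients in the normed space $C(\Omega)/\cP_2$. We compute the limits of the coefficients from \eqref{flat}. Since $b\rho_0=2m\equiv0$,
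$$w\rho_0\equiv-\tfrac r2\,y\rho_0,\qquad D\rho_0=-\tfrac32(y+b)\rho_0\equiv-\tfrac32y\rho_0,\qquad\eta_0\equiv y\rho_0 .$$
So the limit of \eqref{key} is
$$\rho_0\Bigl(\alpha_s+u\cdot\alpha_\theta-y\bigl(\tfrac r2\alpha_r+\alpha\bigr)\Bigr)\equiv0 .$$
The four functions $\rho_0$, $u^1\rho_0$, $u^2\rho_0$, $y\rho_0$ are independent modulo $\cP_2$, because $a$ does not divide the product of $m$ with a nonzero affine function of $(u,y)$. Hence for small $\varepsilon$ the relation \eqref{key} can be solved for the derivatives of $\alpha$, and yields
$$r\,\alpha_r=(-2+o(1))\,\alpha .$$

The sequence of points was arbitrary. So there is $\delta>0$ such that $\alpha^2$ is nonincreasing in $r$ for $r<\delta$. Since $\alpha\to0$ as $r\to0$, we get $\alpha=0$ for $r<\delta$. By \eqref{factor}, $\rho=\eta=0$ for all sufficiently small $r$.

\emph{Step 3: conclusion.} By Lemma \ref{weyl}, $(s,\theta,r)\mapsto(s,\theta,\bar r)$ is locally a homothety on $T\setminus\mu$, where $T$ is a thin tube around $\mu$. The set $T\setminus\mu$ is connected, so after multiplying $\bar g$ by a constant this map is a local isometry. It preserves $s$, hence $\operatorname{grad}s$, and so $\partial\bar r/\partial r=N^2/\bar N^2$. Since $\bar r/r\to1$ as $r\to0$, we obtain $N=\bar N$ and $\bar r=r$.
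\end{proof}

\subsection{Subproblem \ref{S2}: continuation along the light rays.}

Fix local coordinates $\theta^1,\theta^2$ on the sphere and a number $r_0$. Put
$$K=E\sqrt{\det h},\qquad\sigma=\int_{r_0}^r\frac{dr}{\sqrt{\det h}} .$$

\begin{Lem}\label{sympl}
Suppose that $\Phi$ is smooth and symplectic on an open set of bodies. Then on their states over $U$ the following holds.
\begin{itemize}
\item[(a)] $\bar E\bar h=Eh$. In particular, $\bar K=K$.
\item[(b)] Locally, $\bar r$ is a function of $(s,\theta,r,E)$.
\item[(c)] Locally, $\bar\sigma-\sigma$ is a function of $(s,\theta,K)$.
\end{itemize}
\end{Lem}

\begin{proof}
Fix $s$ and identify the two sets of bodies by $\Phi$. The functions $\theta,u$ and the Poisson bracket are then common to both space-times. By \eqref{um},
\begin{equation}\label{bracket}
\{\theta^i,u^j\}=h^{ij}/E,
\end{equation}
which gives (a). The functions $\bar r$ and $\bar E$ commute with $\theta^1,\theta^2$, so they do not depend on $p$. This gives (b), and shows that $\bar\sigma-\sigma$ is a function of $(\theta,\sigma,K)$. Finally, $\{\sigma,K\}=1=\{\bar\sigma,\bar K\}$. Hence $\partial(\bar\sigma-\sigma)/\partial\sigma=\{\bar\sigma-\sigma,K\}=0$.
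\end{proof}

\begin{Prop}\label{rays}
We have $\cD^\circ=\bar\cD^\circ$, and on this set $g=\bar g$ in the coordinates $(s,\theta,r)$.
\end{Prop}

\begin{proof}
Let $(s_0,\theta_0,r_1)\in\cD^\circ$. Choose $r_0<r_1$ so that the part $r\le r_0$ of the ray $(s_0,\theta_0)$ lies in $T$. The future direction of the ray is $-\partial_r$.

Consider a state near the point $(s_0,\theta_0,r_0)$ whose direction is close to $-\partial_r$. Its body follows the ray to the observer and slightly beyond, staying in $T$. If it misses $\mu$, then by (B) its closest approach has $|\xi|$ close to $1$ and $m$ close to $0$. That state is fixed by $\hat\Phi$. Since $g=\bar g$ on $T\setminus\mu$, the state we started from is fixed too. The bodies that miss $\mu$ are dense, so $\hat\Phi$ fixes all such states. Consequently $\Phi$ is defined, smooth and symplectic on all bodies that are close enough to the ray.

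Now consider the states with $(s,\theta)$ near $(s_0,\theta_0)$, $r$ in a neighborhood of $[r_0,r_1]$, $|u|<1$, and $K$ small. For them $m=N^2\det h/K^2$ is large. So their directions are close to $-\partial_r$, and Lemma \ref{sympl} applies. By (c), $\bar\sigma-\sigma$ stays constant when $r$ varies with $s,\theta,u,K$ fixed. It vanishes at $r=r_0$. Thus
$$\bar\sigma(s,\theta,\bar r)=\sigma(s,\theta,r)$$
on all these states, and $\bar r$ is a smooth function of $x$ alone. By (a) and \eqref{um}, so is $\bar m/m$.

By Lemma \ref{weyl}, the map $(s,\theta,r)\mapsto(s,\theta,\bar r)$ is a homothety near the segment $r_0\le r\le r_1$. Near $r=r_0$ it is the identity and an isometry. So it is an isometry along the whole segment, and it preserves $\operatorname{grad}s$, which gives $\bar r=r$. Hence $(s_0,\theta_0,r_1)\in\bar\cD^\circ$, and $g=\bar g$ there. The opposite inclusion follows by symmetry.
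\end{proof}

\subsection{Subproblem \ref{S3}: passing through the cut locus.}

We now finish the proof of Theorem \ref{main}. Let $x$ be a point of the cut locus. Some body of $\cA$ passes through $x$, namely any body through $x$ close enough to a direct ray. By Lemma \ref{states}, its partner is at the same time at a point $\bar x$ of the cut locus of $\bar\mu$, with the same direct rays as $x$. On each of these rays, $x$ and $\bar x$ both correspond to the supremum of $r$ over $\cD^\circ=\bar\cD^\circ$. Together with the symmetric statement, this shows that $\cD=\bar\cD$ and that $X$ and $\bar X$ have the same fibers. Both maps are proper surjections, hence quotient maps. So
$$\varphi\circ X=\bar X$$
defines a homeomorphism $\varphi:W\to\bar W$. It takes $\mu$ to $\bar\mu$, preserves $s$, and is an isometry on $U$. It remains to show that it is smooth.

The closed set $W\setminus U$ is covered by countably many smooth images of 3-manifolds. This is clear for $\mu$. For the conjugate points, recall that along each ray the Jacobian $\Delta$ of $X$ has only zeros of finite order, equal to their multiplicities. So its zero set lies in the union of the hypersurfaces $\{\partial_r^{k-1}\Delta=0,\ \partial_r^k\Delta\ne0\}$, $k\ge1$. Every remaining point has two nonconjugate direct rays. It lies on $\{s_1=s_2\}$, where $s_1,s_2$ are the $s$-components of two local inverses of $X$. This set is a hypersurface near the point, since $\operatorname{grad}s_1$ and $\operatorname{grad}s_2$ are tangent to different rays. Countably many local inverses suffice.

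The states over each of these 3-manifolds form a 6-manifold, which maps smoothly to $G$. By Sard's theorem, almost every body $\gamma$ meets $W\setminus U$ in a countable set. In particular, $U$ is dense.

For such a body, consider the set of parameters near which $\varphi\circ\gamma$ is not increasing for the causal order of $\bar W$. It is closed and countable. It has no isolated points, because the causal order is closed and transitive. Hence it is empty. Any two chronologically related points of $W$ are joined by a timelike geodesic, which we can approximate by such bodies. Using closedness once more, we see that $\varphi$ preserves the causal order. The same holds for $\varphi^{-1}$. Since $I^+$ is the interior of $J^+$, both maps also preserve the chronological order.

A bijection between globally hyperbolic 4-dimensional space-times that preserves the chronological order in both directions is a smooth conformal diffeomorphism. This is a special case of the theorem of Hawking, King, McCarthy and Malament \cite{HKM,Malament}. The conformal factor of $\varphi$ equals $1$ on the dense set $U$, hence everywhere. By construction $\varphi$ takes the ray $(s,\theta)$ to the ray $(s,\theta)$, so it induces $\psi$. Theorem \ref{main} is proved. \qed

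\section{Problem \ref{P2}: what is determined by a small family of bodies?}\label{small}

\subsection{A nondegenerate body and its neighbors determine the metric.}

In this section everything is local. We consider metrics of the form \eqref{metric} on open subsets of $\mathbb R^4$, and bodies are short arcs. The coordinates $\theta^1,\theta^2$ on the sky are arbitrary, so the observer does not even need to measure angles.

For each $s$, the apparent position gives two functions $\theta^1(s),\theta^2(s)$ on the space of bodies. They Poisson commute. So at every body $\gamma$ the forms
\begin{equation}\label{forms}
\Theta(s)=d\theta^1(s)\wedge d\theta^2(s)\ \in\ \Lambda^2T^*_\gamma G
\end{equation}
lie in the 14-dimensional hyperplane annihilated by the Poisson bivector. We call the state of $\gamma$ at time $s_0$ \emph{nondegenerate} if
\begin{itemize}
\item[(i)] the derivatives $\partial_s^k\Theta(s_0)$, $k\ge0$, span this hyperplane, and
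\item[(ii)] the light cone has nonzero shear at the base point, that is, $\partial_rh$ is not proportional to $h$.
\end{itemize}
Both conditions are open.

\begin{Th}\label{generic}
\begin{itemize}
\item[(a)] Let $g,\bar g$ be metrics of the form \eqref{metric}, and let a body $\gamma$ of $g$ be nondegenerate at time $s_0$. Let $\Phi$ be a homeomorphism from a neighborhood of $\gamma$ onto an open set of bodies of $\bar g$ that preserves $\theta(s)$ for all $s$ near $s_0$. Then, near the state of $\gamma$ at time $s_0$, the map $\Phi$ is induced by a homothety preserving $s$ and $\theta$.
\item[(b)] Fix the domain and the function $N$. For a residual set of triples $(V,\beta,h)$ in the $C^\infty$ topology, the nondegenerate states form an open dense set.
\end{itemize}
\end{Th}

\begin{proof}[Proof of (a)]
By (i), finitely many forms $\Theta(s_i)$ with $s_i$ near $s_0$ span the hyperplane at $\gamma$, and hence at all nearby bodies. The covectors $d\theta^j(s_i)$ then span $T^*_\gamma G$, since otherwise the forms would lie in a space of dimension $\binom52=10$. So six of the functions $\theta^j(s_i)$ are local coordinates, and $\Psi=\Phi^{-1}$ is smooth. Being a smooth homeomorphism, it is a local diffeomorphism on an open dense set, by Sard's theorem.

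On that set both Poisson bivectors annihilate all $\Theta(s_i)$, so they are proportional. By continuity, $\Psi^*\omega=\lambda\bar\omega$ everywhere, with a smooth function $\lambda$. Then $d\lambda\wedge\bar\omega=0$, so $\lambda$ is a nonzero constant and $\Phi$ is smooth. The matrix \eqref{bracket} is positive definite for both metrics, so $\lambda>0$. After multiplying $\bar g$ by a constant, $\Phi$ is symplectic.

By Lemma \ref{sympl}, $\bar r=\bar r(s,\theta,r,E)$, and the conformal classes satisfy $[\bar h](s,\theta,\bar r)=[h](s,\theta,r)$. Differentiating in $r$ and using (ii), we get $\partial_{\bar r}[\bar h]\ne0$. Differentiating in $E$ then gives $\partial\bar r/\partial E=0$. So $\bar r$ depends on $x$ alone. By Lemma \ref{sympl}(a) the same is true of $\bar m/m$, and Lemma \ref{weyl} applies.
\end{proof}

\begin{Rem}
The proof shows how to find the events. Linear algebra applied to \eqref{forms} gives $\omega$ up to a function, and the equation $d\omega=0$ fixes this function up to a constant. Two nearby bodies seen on the same ray are then at the same event if and only if their matrices $\{\theta^i,u^j\}$ are proportional. Once the events are known, the tracks become curves in space-time, which is the starting point of \cite{Matveev}.
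\end{Rem}

\subsection{For a generic metric, a generic state is nondegenerate.}

\begin{proof}[Proof of Theorem \ref{generic}(b)]
At a fixed point $x$, condition (i) says that at least one of countably many determinants is nonzero. Each of them is a real-analytic function of $(p,E)$ and of a finite jet of $(V,\beta,h)$ at $x$, and these variables range over a connected set. Suppose that one determinant is not identically zero. Then, for an open dense set of triples, (ii) holds at $x$ and (i) holds for a dense set of velocities at $x$. Intersecting over a countable dense set of points $x$ proves (b). Replacing $r$ by $N^2r$ reduces \eqref{metric} to the case $N=1$, so it is enough to find one metric and one state satisfying (i).

Take $g=-(1+R_{ij}(t)x^ix^j)\,dt^2+\sum_{i=1}^3(dx^i)^2$ with a symmetric matrix $R(t)$, and let $\gamma$ be the line $x=0$. The space $T_\gamma G$ consists of the solutions of $\ddot J+R(t)J=0$ in $\mathbb R^3$. Fix a unit vector $e\in\mathbb R^3$. Near the origin, solve $g^{-1}(ds,ds)=0$ with $s=t$ on the hyperplane $e\cdot x=0$ and with $ds=dt+e\cdot dx$ along $\gamma$. Choose coordinates $(s,\theta,r)$ in which $\operatorname{grad}s=\partial_r$. In them $g$ has the form \eqref{metric} with $N=1$. The covectors $d\theta^1(t),d\theta^2(t)$ measure the component of $J(t)$ orthogonal to $e$. So, up to a nonvanishing factor, $\Theta(t)$ is the form
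\begin{equation}\label{det}
(J_1,J_2)\mapsto\det\bigl(e,J_1(t),J_2(t)\bigr).
\end{equation}

First suppose that on some interval $R$ is constant, with eigenvalues $\kappa_i^2$ where $\kappa_1,\kappa_2,\kappa_3$ are rationally independent, and that $e$ has three nonzero components in its eigenbasis. The space of solutions is the sum of three planes, one for each eigenvector. The twelve frequencies $\pm\kappa_i\pm\kappa_j$, $i<j$, are distinct. So a bivector that annihilates \eqref{det} on the interval has no components mixing different planes. In terms of the initial data $(J,\dot J)$ at any point of the closed interval, it has the form
$$\textstyle\sum C_{ij}\ \partial/\partial J_i\wedge\partial/\partial\dot J_j,$$
where $C$ is symmetric and commutes with $R$.

Now let $R=R_-$ on $[-1,0)$ and $R=R_+$ on $[0,1]$, where $R_\pm$ are two such matrices without a common eigenvector. A symmetric $3\times3$ matrix commuting with both is scalar. So the forms \eqref{det} for $|t|\le1$ span a space of dimension $14$. This property survives when $R$ is replaced by a polynomial that is close to it in $L^1$. The forms \eqref{det} are then analytic in $t$, so their derivatives at $t=0$ span the same space. This is (i).
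\end{proof}

\subsection{A small family does not determine every metric.}

\begin{Ex}\label{ex}
For a function $c(s)$ consider, on the set $\sigma+c(s)>0$, the metric
$$g_c=(\sigma+c(s))\,\bigl(2\,ds\,d\sigma+(d\theta^1)^2+(d\theta^2)^2\bigr).$$
The substitution $r=(\sigma+c)^2/2$ brings it to the form \eqref{metric}. If $K$ denotes the momentum conjugate to $\sigma$, the Hamiltonian is $(|p|^2+\sigma+c(s))/(2K)$. Hence
$$p'=0,\qquad K'=-\frac1{2K},\qquad\theta'=\frac pK .$$
These equations do not contain $c$. So matching the bodies with equal $(\theta,\sigma,p,K)$ at $s=0$ preserves the tracks. On the other hand, the scalar curvature of $g_c$ is $3c'/(\sigma+c)^3$, so the metrics with $c=0$ and $c=s$ are not locally homothetic.
\end{Ex}

Thus the nondegeneracy assumption in Theorem \ref{generic} cannot be dropped. By Theorem \ref{main}, the ambiguity of Example \ref{ex} disappears once the bodies that pass by the observer are included.

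\end{document}
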